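# Chains through rank bands: an $n^{3/2-o(1)}$ lower bound for Ramsey numbers of Boolean lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a two-colouring of the Boolean lattice of dimension $\Omega(n^{3/2}/\sqrt{\log n})$ with no monochromatic induced copy of the $n$-dimensional Boolean lattice. The colouring combines inclusion conditions with size restrictions and is analysed by counting along chains. Two algebraic constructions of the same shape concern forbidden subposets. The first disproves the Bukh–Griggs–Lu conjecture for the six-element crown, one of the two crowns for which it was open. The second shows that the conjectured formula can be wrong by an arbitrarily large factor.

## 1. Introduction

Let $Q_N$ be the family of all subsets of $[N]$, ordered by inclusion. A *weak copy* of a poset $P$ is the image of an injection $\varphi:P\to Q_N$ such that $x\le y$ implies $\varphi(x)\subseteq\varphi(y)$. The copy is *induced* if the converse implication also holds. Logarithms without a base are natural.

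### 1.1 Ramsey numbers

The poset Ramsey number $R(Q_m,Q_n)$ is the least $N$ such that every red/blue colouring of $Q_N$ contains a blue induced $Q_m$ or a red induced $Q_n$. The central problem in this area is the order of growth of $R(Q_n,Q_n)$.

Axenovich and Walzer [3] proved $2n\le R(Q_n,Q_n)\le n^2+2n$. The best upper bound is $n^2-(1-o(1))n\log_2 n$, due to Axenovich and Winter [4]. The lower bound was raised to $2n+1$ by Cox and Stolee [7] and by Bohman and Peng [5], to $2.02n$ by Winter [18], and to $2.7n+O(1)$ by Ivan and Wessels [14]. Very recently, Gajdzica, Hodor and Micek [10] proved that the growth is superlinear.

Our main result is that the exponent of growth is at least $3/2$.

**Theorem 1.** For all sufficiently large $n$ and all $m\le n$,
$$R(Q_m,Q_n)\ \ge\ \Big\lfloor \frac m{14}\Big\rfloor\cdot\Big\lfloor \frac19\sqrt{\frac n{\log n}}\Big\rfloor .$$
In particular, $R(Q_n,Q_n)=\Omega\big(n^{3/2}/\sqrt{\log n}\big)$.

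Superlinearity itself is due to [10]. I did not have access to the body of that paper, so I cannot quote its rate of growth, and the diagonal case of Theorem 1 is new to the extent that it exceeds that rate. The proof below uses nothing from [10].

### 1.2 Forbidden subposets

Let $\mathrm{La}(n,P)$ be the largest size of a family in $Q_n$ with no weak copy of $P$, and put $W_n=\binom n{\lfloor n/2\rfloor}$. Let $e(P)$ be the largest $e$ such that no $e$ consecutive levels of any Boolean lattice contain a weak copy of $P$. Bukh [6] and Griggs and Lu [13] conjectured that
$$\mathrm{La}(n,P)=(e(P)+o(1))W_n. \tag{1}$$
Ellis, Ivan and Leader [9] disproved (1) for $P=Q_d$ with $d\ge4$. Tompkins [17] disproved it for $d=2$, and Patkós for $d=3$ (see [1]). These counterexamples lie in $e(P)+1$ levels, so their constants are at most $e(P)+1$. For $Q_d$, where $e(Q_d)=d$, the best lower bound I know is $d+1-\exp(-\Theta(d))$; see [1, 9].

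The crown $O_{2t}$ is the poset of height two whose Hasse diagram is a cycle of length $2t$. Formula (1) holds for even $t$ (see [13]) and for odd $t\ge7$ [15]. This left $O_6$ and $O_{10}$, for which (1) predicts the constant $1$. We settle the first case in the negative.

**Theorem 2.** Let $\eta=\prod_{i\ge1}(1-2^{-i})=0.2887\ldots$. Then
$$\mathrm{La}(n,O_6)\ge\big(1+\tfrac34\eta-o(1)\big)W_n .$$
In particular, $\mathrm{La}(n,O_6)>1.216\,W_n$ for large $n$.

We also show that $\limsup_n \mathrm{La}(n,P)/W_n$ is not bounded by any function of $e(P)$. For $m\ge2$, let $P_m$ be the poset of subsets of $[m]$ of size at most two. It has height three and lies in three consecutive levels, so $e(P_m)=2$.

**Theorem 3.**

(a) For every fixed $m\ge2$,
$$\lfloor\log_2m\rfloor-1-o(1)\ \le\ \frac{\mathrm{La}(n,P_m)}{W_n}\ \le\ \lceil\log_2(m+2)\rceil+2+o(1).$$

(b) As $d\to\infty$,
$$\liminf_{n\to\infty}\frac{\mathrm{La}(n,Q_d)}{W_n}\ \ge\ \big(\tfrac12-o(1)\big)\,d\log_2d .$$

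### 1.3 Method and credit

Nagy's paper [16] studies configurations described by inclusions together with size restrictions, and analyses them by partitioning chains and counting with Lubell weights, following Griggs, Li and Lu [12].

Size restrictions also appear here, in the construction rather than the forbidden configuration. The lattice is cut into bands of consecutive levels, and membership inside each band is decided by an up-set. In Theorem 1 the up-sets are built from random sets sampled with Lubell weights. One chain count (Lemma 5) then gives the probabilities needed for both colours. Inside a supposed monochromatic cube, we build a chain that leaves each band after few steps, until it runs out of bands.

Modified layered colourings were used in [14, 18]. Our random monotone functions have the same depth-three shape as the functions of Ajtai and Linial [2]. Sections 4 and 5 use the idea of Ellis, Ivan and Leader [9] of labelling the ground set by vectors over a finite field. The distinguished extra vector in Section 4 comes from Grebennikov and Marciano [11].

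## 2. Two lemmas

The first lemma is due to Axenovich and Walzer [3].

**Lemma 4.** Every induced copy of $Q_d$ in $Q_N$ is the image of an inclusion-preserving map $\varphi:2^I\to Q_N$, where $I\subseteq[N]$, $|I|=d$, and $\varphi(X)\cap I=X$ for all $X\subseteq I$.

*Proof.* Let $\varphi:Q_d\to Q_N$ be an induced embedding. For each $i\in[d]$ there is an element $z_i\in\varphi(\{i\})\setminus\varphi([d]\setminus\{i\})$. By monotonicity, $z_i\in\varphi(X)$ if and only if $i\in X$. In particular the $z_i$ are distinct. Identify $i$ with $z_i$. ∎

**Lemma 5.** Let $Y$ and $J$ be disjoint sets, and let $M$ be an integer with $|Y|+|J|\le M-1$. Then
$$\sum_{A\subseteq Y}\binom{M-1}{|A\cup J|}^{-1}=\frac M{M-|Y|}\binom{M-1-|Y|}{|J|}^{-1}.$$

*Proof.* Extend $Y\cup J$ to a set of size $M-1$ and order this set uniformly at random. The initial segments form a random maximal chain. The left side is the expected number of members $F$ of this chain with $F\setminus Y=J$.

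Partition the chains according to the order of the $M-1-|Y|$ elements outside $Y$. Such members $F$ exist exactly when the first $|J|$ of these elements form $J$. This has probability $\binom{M-1-|Y|}{|J|}^{-1}$.

The elements outside $Y$ create $M-|Y|$ gaps, including the two ends. Given their order, each element of $Y$ lies in each gap with equal probability. When such members $F$ exist, their number is one more than the number of elements of $Y$ in gap number $|J|+1$. Its conditional expectation is therefore $1+|Y|/(M-|Y|)=M/(M-|Y|)$. ∎

## 3. Proof of Theorem 1

We may assume $m\ge14$. Put
$$H=\Big\lfloor\frac m{14}\Big\rfloor,\qquad B=\Big\lfloor\frac19\sqrt{\frac n{\log n}}\Big\rfloor,\qquad N=BH-1,\qquad \nu=8B\log n,\qquad K=\lfloor e^{\nu/2}\rfloor .$$
We have $7H\le n/2$ and $4\nu B\le 32n/81$. For large $n$ we also have $\nu\ge\sqrt n$ and $N\le n^2$. Hence, for large $n$,
$$7H+4\nu B\le n,\qquad 4B+4\le n,\qquad \tfrac12Ke^{-\nu/4}\ge2N+1. \tag{2}$$
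It suffices to colour $Q_N$ with no blue induced $Q_m$ and no red induced $Q_n$.

### 3.1 The colouring

For $b\in[B]$, *band $b$* consists of the sets $Y\subseteq[N]$ with $(b-1)H\le|Y|<bH$. The bands partition $Q_N$. Put $M_b=(b+1)H$, so that
$$H<M_b-|Y|\le2H\qquad\text{for every } Y\text{ in band }b. \tag{3}$$
Give each $F\subseteq[N]$ with $|F|\le M_b-1$ the weight
$$w_b(F)=\frac{2\nu H}{M_b}\binom{M_b-1}{|F|}^{-1}.$$
By Lemma 5, for disjoint $Y,J\subseteq[N]$ with $|Y|+|J|\le M_b-1$,
$$\sum_{F:\ F\setminus Y=J}w_b(F)=\frac{2\nu H}{M_b-|Y|}\binom{M_b-1-|Y|}{|J|}^{-1}. \tag{4}$$

For each $b\in[B]$ and $t\in[K]$, form a random family $\mathcal G_{b,t}$ by including each such $F$ with probability $1-e^{-w_b(F)}$. All choices are independent. If a collection of sets has total weight $w$, then $\mathcal G_{b,t}$ misses it with probability $e^{-w}$, and the expected number of its sets in $\mathcal G_{b,t}$ is at most $w$.

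Call a set *$(b,t)$-free* if it contains no member of $\mathcal G_{b,t}$. Every subset of a $(b,t)$-free set is $(b,t)$-free.

**Colour a set in band $b$ blue if it is $(b,t)$-free for at least one $t\in[K]$, and red otherwise.**

### 3.2 Moving down

**Lemma 6.** With probability greater than $1/2$, the following holds. For every $b$, every $Y$ in band $b$ and every $S\subseteq Y$ with $|S|=7H$, there are $t\in[K]$ and $J\subseteq S$ such that $|J|\le4\nu$ and $Y\setminus J$ is $(b,t)$-free.

*Proof.* Fix $Y$, $S$ and $t$, and consider two events:

1. No member of $\mathcal G_{b,t}$ is contained in $Y\setminus S$.
2. At most $4\nu$ members of $\mathcal G_{b,t}$ are contained in $Y$ and meet $S$.

By (3) and (4), the subsets of $Y\setminus S$ have total weight
$$\frac{2\nu H}{M_b-|Y|+7H}\le\frac\nu4 .$$
So the first event has probability at least $e^{-\nu/4}$. The subsets of $Y$ have total weight at most $2\nu$, so the second event has probability at least $1/2$ by Markov's inequality. The two events concern disjoint collections of sets, so they are independent.

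If both occur, choose one element of $S$ from each member of $\mathcal G_{b,t}$ contained in $Y$. The chosen elements form a suitable set $J$.

Different values of $t$ are independent. By (2), the probability that no $t$ works is at most $\exp(-\frac12Ke^{-\nu/4})\le e^{-2N-1}$. There are at most $3^N$ pairs $(Y,S)$, and $3^Ne^{-2N-1}<1/2$. ∎

### 3.3 Moving up

In the upward direction we bound the total cost along a chain.

Let $I\subseteq[N]$ and let $Y$ lie in band $b$. Define $c_t(I,Y)$ to be the least size of a set $J\subseteq I\setminus Y$ for which $Y\cup J$ is not $(b,t)$-free. If there is no such set of size less than $H$, put $c_t(I,Y)=H$ instead. Let
$$c(I,Y)=\sum_{t=1}^Kc_t(I,Y).$$
Call a nonempty chain $\mathcal C\subseteq Q_N$ *$I$-admissible* if it has at most one member in each band and $|I\setminus Y|\ge2H$ for all $Y\in\mathcal C$.

**Lemma 7.** With probability greater than $1/2$, every $I\subseteq[N]$ and every $I$-admissible chain $\mathcal C$ satisfy
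$$\sum_{Y\in\mathcal C}c(I,Y)<H .$$

*Proof.* Fix $I$, and fix $Y$ in band $b$ with $|I\setminus Y|\ge2H$. Let $1\le j\le H$. If $c_t(I,Y)\ge j$, then $\mathcal G_{b,t}$ has no member $F$ with $F\setminus Y\subseteq I$ and $|F\setminus Y|\le j-1$.

By (3), we have $H\le M_b-1-|Y|<2H\le|I\setminus Y|$. So (4) applies, and these sets $F$ have total weight
$$\frac{2\nu H}{M_b-|Y|}\sum_{i=0}^{j-1}\binom{|I\setminus Y|}{i}\binom{M_b-1-|Y|}{i}^{-1}\ \ge\ \nu j .$$
Thus $\Pr\big(c_t(I,Y)\ge j\big)\le e^{-\nu j}$, and
$$\mathbb E\,e^{\nu c_t(I,Y)/4}\le1+\sum_{j\ge1}e^{-3\nu j/4}\le1+2e^{-3\nu/4}.$$
By independence over $t$,
$$\mathbb E\,e^{\nu c(I,Y)/4}\le\exp\big(2Ke^{-3\nu/4}\big)\le\exp\big(2e^{-\nu/4}\big)\le2 .$$

Now fix an $I$-admissible chain $\mathcal C$. Its members lie in different bands, so their costs are independent. Markov's inequality gives
$$\Pr\Big(\sum_{Y\in\mathcal C}c(I,Y)\ge H\Big)\le2^Be^{-\nu H/4}=2^Bn^{-2BH}.$$

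There are at most $(B+1)^N$ nonempty chains with at most $B$ members. To see this, repeat the largest member to obtain a nested sequence of length $B$, and record for each element of $[N]$ when it first appears, if ever. There are $2^N$ choices of $I$. By (2), the total probability of failure is at most
$$(2B+2)^N\,2^B\,n^{-2BH}\le(4B+4)^{BH}n^{-2BH}\le n^{-BH}<\tfrac12 . \qquad∎$$

### 3.4 There is no monochromatic cube

Fix families $\mathcal G_{b,t}$ for which the conclusions of Lemmas 6 and 7 both hold.

**No red $Q_n$.** Suppose that $\varphi:2^I\to Q_N$ is a red copy as in Lemma 4, with $|I|=n$.

Let $X\subseteq I$ with $|X|\ge7H$, and let $b$ be the band of $Y=\varphi(X)$. Since $X\subseteq Y$, Lemma 6 gives $t$ and $J\subseteq X$ such that $|J|\le4\nu$ and $Y\setminus J$ is $(b,t)$-free.

The set $\varphi(X\setminus J)$ is contained in $Y$ and is disjoint from $J$, so it is $(b,t)$-free. It is red, so it cannot lie in band $b$. Hence it lies in a lower band.

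Start from $X=I$ and repeat this step. Since $n\ge7H+4\nu B$, we can perform it $B$ times. This gives sets in $B+1$ different bands, a contradiction.

**No blue $Q_m$.** Suppose that $\varphi:2^I\to Q_N$ is a blue copy as in Lemma 4, with $|I|=m\ge3H$. We construct sets $\emptyset=X_1\subseteq X_2\subseteq\cdots\subseteq I$ such that the images $Y_k=\varphi(X_k)$ lie in strictly increasing bands and
$$|X_k|\le\sum_{i<k}c(I,Y_i)<H. \tag{5}$$

Suppose that $X_1,\dots,X_k$ have been constructed. For $i\le k$ we have $|I\setminus Y_i|=m-|X_i|\ge2H$. So $\{Y_1,\dots,Y_k\}$ is $I$-admissible, and Lemma 7 gives
$$\sum_{i\le k}c(I,Y_i)<H .$$

Let $b$ be the band of $Y_k$. Every $c_t(I,Y_k)$ is less than $H$. So for each $t$ there is a set $J_t\subseteq I$ of size $c_t(I,Y_k)$ such that $Y_k\cup J_t$ is not $(b,t)$-free. Put
$$X_{k+1}=X_k\cup J_1\cup\dots\cup J_K .$$
Then (5) holds for $k+1$.

The set $Y_{k+1}$ contains every $Y_k\cup J_t$, so it is not $(b,t)$-free for any $t$. It is blue, so it cannot lie in band $b$. Hence it lies in a higher band.

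The construction therefore never stops, although there are only $B$ bands. This contradiction shows that $R(Q_m,Q_n)\ge N+1=BH$, which proves Theorem 1. ∎

## 4. The crown: proof of Theorem 2

Let $k=\lfloor n/2\rfloor$, and take vectors $v,v_1,\dots,v_n\in\mathbb F_2^{k+1}$. For $Z\subseteq[n]$, write $\langle Z\rangle$ for the span of $\{v_x:x\in Z\}$. Define
$$\mathcal F=\{A:|A|=k,\ v\notin\langle A\rangle\}\ \cup\ \{E:|E|=k+1,\ v\in\langle E\rangle\}.$$

**The family $\mathcal F$ contains no $O_6$.** A copy would consist of three distinct $k$-sets $A_1,A_2,A_3\in\mathcal F$ whose three pairwise unions are distinct $(k+1)$-sets in $\mathcal F$.

Put $C=A_1\cap A_2$, so that $|C|=k-1$. The set $A_3$ misses exactly one element of $A_1$ and exactly one element of $A_2$. If it missed some $c\in C$, then $A_3=(A_1\cup A_2)\setminus\{c\}$, and the three unions would coincide. Hence $A_i=C\cup\{x_i\}$ for $i=1,2,3$.

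Work modulo $\langle C\rangle$. For $i\ne j$, the vector $v$ lies in the span of $v_{x_i}$ and $v_{x_j}$, but not in the span of either one alone. Over $\mathbb F_2$ this forces
$$v\equiv v_{x_1}+v_{x_2},\qquad v\equiv v_{x_1}+v_{x_3},\qquad v\equiv v_{x_2}+v_{x_3}.$$
Adding the three congruences gives $v\equiv0$. This contradicts $v\notin\langle A_1\rangle$.

**The size of $\mathcal F$.** Choose all the vectors independently and uniformly at random. Let $\lambda(\mathcal F)=\sum_{F\in\mathcal F}\binom n{|F|}^{-1}$ be the Lubell function. Fix sets $A\subset E$ of sizes $k$ and $k+1$. Then
$$\mathbb E\,\lambda(\mathcal F)=\Pr(v\notin\langle A\rangle)+\Pr(v\in\langle E\rangle)=1+\Pr\big(v\in\langle E\rangle\setminus\langle A\rangle\big).$$
Given that $\langle A\rangle$ has codimension $j$, the last event has probability $(1-2^{-j})2^{-j}$.

Expose the $k$ vectors of $A$ one at a time. The codimension is $1$ when every vector raises the rank. This has probability
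$$\prod_{i=2}^{k+1}(1-2^{-i})\ \longrightarrow\ 2\eta .$$
The codimension is $2$ when exactly one vector fails to raise the rank. Summing over the rank $r$ at which the failure occurs, this has probability
$$\Big(\sum_{r=0}^{k-1}2^{r-k-1}\Big)\prod_{i=3}^{k+1}(1-2^{-i})\ \longrightarrow\ \frac12\cdot\frac{8\eta}3=\frac{4\eta}3 .$$
Therefore
$$\mathbb E\,\lambda(\mathcal F)\ge1+\frac14\cdot2\eta+\frac3{16}\cdot\frac{4\eta}3-o(1)=1+\frac34\eta-o(1).$$
Some choice of vectors attains at least the expectation. Levels $k$ and $k+1$ both have $(1-o(1))W_n$ sets, and Theorem 2 follows. ∎

## 5. Unbounded gaps: proof of Theorem 3

**Lemma 8.** Let $1\le h\le D\le n$. There is a family $\mathcal I$ in levels $D-h,\dots,D$ of $Q_n$ that has $\lambda(\mathcal I)\ge h-1$ and contains no weak copy of $P_m$ for any $m\ge2^h$.

*Proof.* Choose $v_1,\dots,v_n\in\mathbb F_2^D$ independently and uniformly. Let $\mathcal I$ consist of the sets $Z$ in these levels for which the vectors $(v_x)_{x\in Z}$ are linearly independent.

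A set of size $D-j$ has fewer than $2^{D-j}$ nonempty subsets, and each of them has vector sum zero with probability $2^{-D}$. So the set is dependent with probability less than $2^{-j}$. Hence
$$\mathbb E\,\lambda(\mathcal I)\ge\sum_{j=0}^h(1-2^{-j})\ge h-1 .$$
Fix vectors for which $\lambda(\mathcal I)\ge h-1$.

Suppose that $\mathcal I$ contains a weak copy of $P_m$, with bottom set $Y$ and middle sets $A_1,\dots,A_m$. The quotient $\mathbb F_2^D/\langle Y\rangle$ has $2^{D-|Y|}\le2^h$ elements. Let $s_i$ be the class of $\sum_{x\in A_i\setminus Y}v_x$ in this quotient.

Each $s_i$ is nonzero, since $A_i$ is independent and properly contains $Y$. For $i\ne j$, the class $s_i+s_j$ is represented by the sum over $A_i\triangle A_j$, which is a nonempty set disjoint from $Y$. The set $A_i\cup A_j$ lies inside a member of $\mathcal I$ and is therefore independent. So $s_i\ne s_j$. It follows that $m\le2^h-1$. ∎

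*Proof of Theorem 3(a).* For the lower bound, apply Lemma 8 with $h=\lfloor\log_2m\rfloor$ and $D=\lfloor n/2\rfloor$. Each level used has $(1-o(1))W_n$ sets.

For the upper bound we use two published results.

- De Bonis and Katona [8]: for fixed $s$, a family in which no member has $s$ proper supersets in the family has size at most $(1+o(1))W_n$.
- Griggs, Li and Lu [12]: for $m\ge2$, a family with no distinct sets $Y,A_1,\dots,A_m,C$ satisfying $Y\subset A_i\subset C$ for all $i$ has size at most $(\lceil\log_2(m+2)\rceil+1)W_n$.

Let $\mathcal F$ contain no weak $P_m$. Let $\mathcal F_0$ consist of its members with fewer than $\binom m2$ proper supersets in $\mathcal F$. The first result applies to $\mathcal F_0$.

The second result applies to $\mathcal F\setminus\mathcal F_0$. Indeed, if that family contained such sets $Y,A_1,\dots,A_m,C$, then $Y$, the $A_i$ and $\binom m2$ proper supersets of $C$ would form a weak $P_m$ in $\mathcal F$. Adding the two bounds completes the proof. ∎

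*Proof of Theorem 3(b).* For large $d$, put
$$h=\Big\lfloor\log_2\frac d{\log_2d}\Big\rfloor,\qquad B=\Big\lfloor\frac{d-2^h}2\Big\rfloor .$$
Split the middle $B(h+1)$ levels of $Q_n$ into $B$ bands of $h+1$ consecutive levels. Take a family from Lemma 8 in each band, and let $\mathcal F$ be the union of these families. For fixed $d$ and $n\to\infty$,
$$|\mathcal F|\ge\big(B(h-1)-o(1)\big)W_n .$$
Also $B(h-1)=(\frac12-o(1))\,d\log_2d$ as $d\to\infty$.

Suppose that $\varphi:Q_d\to\mathcal F$ gives a weak copy. Let $X\subseteq[d]$ satisfy $d-|X|\ge2^h$. The sets obtained by adding at most two elements to $X$ form a copy of $P_{d-|X|}$. By Lemma 8, their images cannot all lie in one band. So we can add at most two elements to $X$ and move its image to a higher band.

Starting from $X=\emptyset$, we can do this $B$ times. This gives sets in $B+1$ different bands, a contradiction. ∎

## 6. What remains open

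Theorem 1 does not determine the order of $R(Q_n,Q_n)$, which lies between $n^{3/2}/\sqrt{\log n}$ and $n^2$. Theorem 2 refutes the conjectured value for $O_6$ but does not give the true constant. The crown $O_{10}$ is not decided here.
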